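\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\vb}{\mathsf{vb}}
\newcommand{\vr}{\mathsf{vr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Spencer's Theorem for Arbitrary Norms:\\
Partial Coloring Bounds via Volume Ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
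Spencer's theorem says that vectors in the unit ball of $\ell_\infty^d$ have a
signed sum of norm $O(\sqrt d)$. We determine which normed spaces satisfy this
bound in all of their quotients. The main tool is a lifting theorem: every
$n$-dimensional projection of a symmetric convex body in $\R^d$ has volume
radius within a factor $O(\log(2d/n))$ of the projection of a single
$n$-dimensional section. Our results are as follows.

\head{Spencer's Theorem for Arbitrary Norms.} Let $X$ have dimension $d$, and
suppose that the subspaces of $X^*$ of dimension at most $n\le d$ have volume
ratio at most $V$. Then any $n$ vectors in the unit ball of $X$ can be
efficiently colored with discrepancy $O(V\sqrt n\log(2d/n))$.

\head{A Characterization.} Up to universal factors, the best constant in
Spencer's bound over all quotients of $X$ equals the largest volume ratio of a
subspace of $X^*$. So the bound holds uniformly in the finite-dimensional
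quotients of a Banach space exactly when its dual has weak cotype $2$. Reis's
recent solution of Schechtman's zonotope problem is the case $X^*=\ell_1$.

\head{Matrix Discrepancy Modulo a Subspace.} For $n\le d$ symmetric
contractions of any size and any subspace $W$ of codimension $d$, some signed
sum is within $O(\sqrt{n\log(2d/n)})$ of $W$ in operator norm. This is optimal.
It contains both the zonotope theorem and the block diagonal matrix Spencer
theorem of Dadush, Jiang and Reis.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

A basic problem in discrepancy theory is to choose signs for given vectors
$v_1,\dots,v_n$ so that the signed sum is short. In Euclidean space, random
signs give the best worst-case bound. In $\ell_\infty^d$ they lose a
logarithmic factor, which Spencer showed how to avoid.

\begin{theorem}[Spencer \cite{Spe85}]\label{thm:spencer}
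If $n\le d$ and $v_1,\dots,v_n\in[-1,1]^d$, then some $x\in\{\pm1\}^n$
satisfies $\|\sum_i x_iv_i\|_\infty\lesssim\sqrt{n\log(2d/n)}$.
\end{theorem}

This paper asks which property of the norm is responsible for this phenomenon.

\head{Balancing in a Normed Space.} Let $X$ be a normed space of dimension $d$
with unit ball $B_X$. Its \emph{vector balancing constant} is
\[
\vb(X):=\sup_{n\ge1}\ \max_{v_1,\dots,v_n\in B_X}\ \min_{x\in\{\pm1\}^n}
\Big\|\sum_{i=1}^n x_iv_i\Big\|_X .
\]
One always has $\sqrt d\lesssim\vb(X)\le 2d$ \cite{Ban93,BG81}. The space
$\ell_1^d$ is at the top of this range. Theorem~\ref{thm:spencer} and linear
algebra place $\ell_\infty^d$ at the bottom.

\head{Zonotopes.} A \emph{quotient} of $X$ is a space whose unit ball is a
linear image of $B_X$. The duals of the quotients of $X$ are the subspaces of
$X^*$. Linear images of cubes are called zonotopes, and Schechtman asked in 2002
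whether every zonotope in $\R^d$ has vector balancing constant $O(\sqrt d)$.
Bozzai, Reis and Rothvoss \cite{BRR23} proved this up to a factor
$\log\log\log d$. Reis \cite{Rei26} recently settled the question by extending
Theorem~\ref{thm:spencer} to all zonotopes.

\head{Matrices.} Dadush, Jiang and Reis \cite{DJR22} treated the operator norm
by covering the polar of the discrepancy body. For $m\times m$ block diagonal
matrices with blocks of size $h$, they obtained discrepancy
$O(\sqrt{n\max(1,\log(hm/n))})$. Since $hm$ is the dimension of the space of
such matrices, this bound has exactly the form of Theorem~\ref{thm:spencer}.
The two examples suggest a general theorem in which the linear dimension plays
the role of the number of constraints.

\head{The Challenge in Using Partial Coloring for General Norms.} The partial
coloring method assigns signs to half of the remaining vectors in each round.
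When $k$ vectors remain, the cost of the round is governed by the size of
\[
P=\{(\inn{v_1}{y},\dots,\inn{v_k}{y}):y\in B_{X^*}\},
\]
which is a $k$-dimensional \emph{projection} of the dual ball. In the examples
above, the dual ball has nearly Euclidean \emph{sections} in the sense of
volume. Projections do not inherit this property: every symmetric polytope is a
projection of a cross-polytope. The loss must therefore depend on the dimension.
A loss of $\log d$ spoils the first round. A loss of $\sqrt{d/k}$ makes every
round cost $\sqrt d$, and there are logarithmically many rounds. We need a
comparison of projections with sections whose loss grows slowly in $d/k$ and
depends on nothing else.

\subsection{Our Results}

The \emph{volume ratio} of a $k$-dimensional normed space $E$ is
$\vr(E):=(\vol(B_E)/\vol(J))^{1/k}$, where $J$ is the ellipsoid of largest
volume inside $B_E$. We write $\vr_n(Y)$ for the supremum of $\vr(E)$ over
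subspaces $E\subseteq Y$ with $1\le\dim E\le n$. All implied constants are
universal. ``Efficiently'' means in randomized polynomial time, given an oracle
for the norm.

\head{Spencer's Theorem for Arbitrary Norms.} Our first result holds in every
normed space.

\begin{theorem}[Spencer's Theorem for Arbitrary Norms]\label{thm:main}
Let $X$ be a real normed space of dimension $d$ and let $v_1,\dots,v_n\in B_X$.
If $n\le d$, one can efficiently find $x\in\{\pm1\}^n$ with
\[
\Big\|\sum_{i=1}^n x_iv_i\Big\|_X\lesssim \vr_n(X^*)\cdot\sqrt n\,\log(2d/n).
\]
If $n>d$, the same holds with right-hand side $\vr_d(X^*)\sqrt d$.
\end{theorem}

\head{A Characterization.} The volume ratio is the correct parameter.

\begin{theorem}[Characterization]\label{thm:char}
For every nonzero real Banach space $X$,
\[
\sup_{Q}\frac{\vb(Q)}{\sqrt{\dim Q}}\ \asymp\ \sup_{E}\ \vr(E),
\]
where $Q$ ranges over the nonzero finite-dimensional quotients of $X$ and $E$
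over the nonzero finite-dimensional subspaces of $X^*$.
\end{theorem}

The right-hand side is a classical invariant. Bourgain and Milman \cite{BM87}
bounded it by a function of the cotype $2$ constant of $X^*$. This is the least
$C$ such that $\sum_i\|y_i\|^2\le C^2\,\E\|\sum_i\varepsilon_iy_i\|^2$ for all
finite sequences $y_i\in X^*$, where the $\varepsilon_i$ are random signs.
Milman and Pisier \cite{MP86} proved that it is finite precisely when $X^*$ has
the property they called \emph{weak cotype $2$}. This gives the following.

\begin{corollary}\label{cor:cotype}
A Banach space $X$ admits a constant $C$ with $\vb(Q)\le C\sqrt{\dim Q}$ for all
finite-dimensional quotients $Q$ if and only if $X^*$ has weak cotype $2$. If
$X^*$ has cotype $2$, then $C$ depends only on the cotype constant.
\end{corollary}

For duals of cotype $2$, the general bound from random signs is
$O(\sqrt d\log d)$, and Corollary~\ref{cor:cotype} removes the logarithm. The
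case $X^*=\ell_1$ answers Schechtman's question. The corollary also covers the
quotients of every $C^*$-algebra \cite{Tom74}, of every $2$-convex Banach
lattice, and of the disc algebra \cite{Bou84}.

\head{Matrix Discrepancy Modulo a Subspace.} For quotients of the operator norm
we obtain the optimal power of the logarithm. Let $\Sym^m$ denote the real
symmetric $m\times m$ matrices.

\begin{theorem}[Matrix Discrepancy Modulo a Subspace]\label{thm:matrix}
Let $W\subseteq\Sym^m$ be a subspace of codimension $d$, and let
$A_1,\dots,A_n\in\Sym^m$ satisfy $\|A_i\|_\op\le1$. If $n\le d$, one can
efficiently find $x\in\{\pm1\}^n$ with
\[
\min_{M\in W}\Big\|\sum_{i=1}^n x_iA_i-M\Big\|_\op\lesssim\sqrt{n\log(2d/n)}.
\]
If $n>d$, the same holds with right-hand side $\sqrt d$.
\end{theorem}

The bound does not involve $m$. In words, $d$ prescribed linear measurements
cannot distinguish the signed sum from a matrix of norm
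$O(\sqrt{n\log(2d/n)})$. If $W$ contains all matrices with zero diagonal, this
is the theorem of \cite{Rei26}. If $W$ consists of the matrices whose diagonal
blocks vanish, it gives the block diagonal theorem of \cite{DJR22}. In both
cases the reason is that erasing the entries outside the diagonal blocks does
not increase the operator norm.

\head{Projections versus Sections.} Theorem~\ref{thm:main} rests on a statement
about convex bodies.

\begin{theorem}[Lifting]\label{thm:lift}
Let $B\subseteq\R^d$ be a symmetric convex body and $\cA:\R^d\to\R^n$ a linear
surjection. There is an $n$-dimensional subspace $E\subseteq\R^d$ with
\[
\vol_n(\cA B)^{1/n}\lesssim\log(2d/n)\cdot\vol_n\big(\cA(B\cap E)\big)^{1/n}.
\]
\end{theorem}

Our results have two limitations. They do not imply the matrix Spencer theorem
\cite{AS26,Kat26}, which concerns $n\approx\sqrt d$ matrices and $W=\{0\}$.
Also, for general norms and $n\ll d$ we do not determine the power of the
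logarithm.

\begin{question}
Can $\log(2d/n)$ be replaced by $\sqrt{\log(2d/n)}$ in Theorem~\ref{thm:main}?
\end{question}

\subsection{Overview of Our Approach}

\head{From Sections to Colorings.} Let $\cA y:=(\inn{v_i}{y})_{i\le n}$, so that
$P=\cA B_{X^*}$. By \cite{DJR22}, a partial coloring of discrepancy $O(T)$
exists once $P$ is covered by $2^{O(n)}$ cubes of radius $T/n$. An ellipsoid
inside $B_{X^*}$ is mapped into $[-1,1]^n$, so by Hadamard's inequality its
image has volume at most that of the Euclidean unit ball. A section of bounded
volume ratio thus has a small image, and by Theorem~\ref{thm:lift} so does the
whole dual ball. Applying this to every subset of the vectors yields the cover.

\head{Lifting by Maximizing a Determinant.} To find the section, we consider
Gaussian measures that essentially lie in $B$, and pick the one whose image
under $\cA$ has the largest determinant. The first-order condition bounds the
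Gaussian width of a normalized image of $B$ when the maximizing point is
required to depend linearly on the Gaussian vector. Dropping linearity costs
the logarithm of the distance from $B$ to an ellipsoid, which may be of order
$\log d$.

\head{Spending the Covering Budget.} A factor $2^{O(n)}$ in an $n$-dimensional
volume is harmless. We may therefore replace $B$ by any body $B'$ such that each
is covered by $2^{O(n)}$ translates of twice the other. Pisier's regular
ellipsoid provides such a $B'$ at distance $O((d/n)^2)$ from an ellipsoid. This
turns $\log d$ into $\log(2d/n)$. The body $B'$ need not retain any good
property of $B$, because it is used only to select the subspace.

\head{Truncating the Spectrum.} For matrices we cut the dual ball into
$2^{O(n)}$ pieces, each inside a translate of its John ellipsoid dilated by
$d/n$. On such a piece, the large eigenvalues of a Gaussian matrix series matter
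only through their weight in one fixed density matrix. That weight has a
subgaussian tail regardless of the size of the matrices.

\subsection{Further Related Work}

\head{Volume and Discrepancy.} The geometric form of partial coloring is due to
Gluskin \cite{Glu89} and Giannopoulos \cite{Gia97}. Volumetric lower bounds go
back to Lov\'asz, Spencer and Vesztergombi \cite{LSV86} and Banaszczyk
\cite{Ban93}. The lower bound in Theorem~\ref{thm:char} is their argument, and
our contribution is the matching upper bound. Dadush, Nikolov, Talwar and
Tomczak-Jaegermann \cite{DNTT18} showed that the volumes of the coordinate
sections of the discrepancy body control partial colorings.
Lemma~\ref{lem:cover} below is a dual form of that principle.

\head{Local Theory of Normed Spaces.} The ingredients of
Theorem~\ref{thm:lift} are classical. The determinant argument is due to Lewis
\cite{Lew79} and Figiel and Tomczak-Jaegermann \cite{FT79}, and related
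comparisons of volumetric quantities appear in \cite{PT89}. Replacing a body by
a nearly Euclidean one is the idea behind Milman's isomorphic symmetrization
\cite{Mil88}. The iteration in Lemma~\ref{lem:john-cover} is in the spirit of
\cite{BM87,MP86}. We carry out the replacement at the scale of the target
dimension $n$, which makes the costs of the coloring rounds summable.

\head{Matrix Spencer and Koml\'os.} The case $W=\{0\}$ of
Theorem~\ref{thm:matrix} is due to \cite{DJR22} and to Hopkins, Raghavendra and
Shetty \cite{HRS22}. After work of Bansal, Jiang and Meka \cite{BJM23}, the
matrix Spencer conjecture was proved by Akbas and Sra \cite{AS26} and by
Kathuria \cite{Kat26}. Those bounds grow with $m/n$, so they are incomparable
with Theorem~\ref{thm:matrix}. The Koml\'os conjecture was proved by Guo, Fang
and Lu \cite{GFL26}. We use neither of these two theorems.

\section{Preliminaries}

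\head{Norms and Convex Bodies.} Logarithms are natural. A convex body is
\emph{symmetric} if it equals its negative, and all ellipsoids are centered at
the origin. We write $B_p^n$ for the unit ball of $\ell_p^n$ and $K^\circ$ for
the polar of $K$. Recall that $\vol_n(B_2^n)^{1/n}\le\sqrt{2\pi e/n}$. On
$\Sym^m$ we use $\inn{A}{U}=\tr(AU)$, under which the operator norm is dual to
the trace norm. Proofs of Theorems~\ref{thm:john}, \ref{thm:regular},
\ref{thm:width} and \ref{thm:kconv} can be found in \cite{AGM15,Pis89}.

\begin{theorem}[John]\label{thm:john}
Let $Y$ be a normed space of dimension $d$, let $J$ be the largest ellipsoid in
$B_Y$, and let $|\cdot|$ be the norm with unit ball $J$. Then
$B_Y\subseteq\sqrt d\,J$. Moreover, there are finitely many
$\phi_j\in B_{Y^*}$ and $c_j>0$ with $\sum_jc_j=d$ and
$|y|^2=\sum_jc_j\phi_j(y)^2$ for all $y\in Y$.
\end{theorem}

\head{Covering Numbers.} Let $\cN(K,T)$ be the least number of translates of $T$
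needed to cover $K$. If $C$ and $T$ are symmetric convex sets and
$y'\in C\cap(y+T)$, then taking differences shows
\begin{equation}\label{eq:piece}
C\cap(y+T)\subseteq y'+2(C\cap T).
\end{equation}

\begin{theorem}[Regular Ellipsoid, {\cite[Chapter 7]{Pis89}}]\label{thm:regular}
There is a universal $c>0$ such that every symmetric convex body
$B\subseteq\R^d$ has an ellipsoid $D$ with
$\max\{\cN(B,tD),\cN(D,tB)\}\le e^{cd/t}$ for all $t\ge1$.
\end{theorem}

\head{Gaussian Measure.} Let $g$ be a standard Gaussian vector in $\R^n$, with
law $\gamma_n$. The \emph{width} of $P\subseteq\R^n$ is
$w(P):=\E\sup_{p\in P}\inn{g}{p}$.

\begin{theorem}[Urysohn, Sudakov]\label{thm:width}
Let $P\subseteq\R^n$ be compact and convex. Then
$\vol_n(P)^{1/n}\lesssim w(P)/n$. If $P$ contains $N$ points at pairwise
Euclidean distance at least $r$, then $\log N\lesssim w(P)^2/r^2$. In
particular, $\log\cN(P,rB_2^n)\lesssim w(P)^2/r^2$.
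\end{theorem}

\begin{theorem}[$K$-Convexity, {\cite[Chapter 2]{Pis89}}]\label{thm:kconv}
Let $\|\cdot\|$ be a norm on $\R^d$ whose unit ball $B$ satisfies
$D\subseteq B\subseteq\Delta D$ for some ellipsoid $D$. For a measurable
$f:\R^n\to B$, the $d\times n$ matrix $h:=\E[f(g)g^\top]$ satisfies
$(\E\|hg\|^2)^{1/2}\lesssim\log(2\Delta)$.
\end{theorem}

\head{Operators on Matrices.} We use the noncommutative little Grothendieck
inequality.

\begin{theorem}[\cite{Pis78,Haa85}]\label{thm:gt}
Let $u$ be a linear map from $(\mathbb C^{m\times m},\|\cdot\|_\op)$ to a complex
Hilbert space. There are positive semidefinite $\rho_1,\rho_2$ of trace one such
that, for all $Z$,
\[
\|u(Z)\|^2\le\|u\|^2\big(\tr(\rho_1Z^*Z)+\tr(\rho_2ZZ^*)\big).
\]
\end{theorem}

\section{Our Framework for Partial Coloring}

\subsection{Coloring via Covering Numbers}

The next statement combines the covering criterion of
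\cite[Section 3.1]{DJR22} with the partial coloring algorithm of Reis and
Rothvoss \cite{RR23}, which is restated in the same section.

\begin{theorem}[\cite{DJR22,RR23}]\label{thm:partial}
For every $\alpha>0$ there is $C_\alpha>0$ with the following property. Let
$K\subseteq\R^k$ be a symmetric convex body with
$\cN(K^\circ,k^{-1/2}B_2^k)\le2^{\alpha k}$, and let $z\in(-1,1)^k$. Then one can
efficiently find $z'\in[-1,1]^k$ such that $z'-z\in C_\alpha K$ and at least
$k/2$ coordinates of $z'$ are $\pm1$.
\end{theorem}

Given $v_1,\dots,v_n\in X$ and $S\subseteq[n]$, define
\[
\cA_Sy:=(\inn{v_i}{y})_{i\in S}\quad(y\in X^*),\qquad P_S:=\cA_SB_{X^*}.
\]
Thus $P_S$ is the polar of
$K_S:=\{x\in\R^S:\|\sum_{i\in S}x_iv_i\|_X\le1\}$. We will also use that
\begin{equation}\label{eq:log}
\log(2d/k)\le\big(1+2\log(r/k)\big)\log(2d/r)\le8(r/k)^{1/4}\log(2d/r)
\qquad(1\le k\le r\le d).
\end{equation}

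\begin{lemma}\label{lem:iterate}
Let $\dim X=d$, $r:=\min(n,d)$, $V>0$ and $\theta\in\{1/2,1\}$. Suppose that
every $S\subseteq[n]$ of size $1\le k\le r$ satisfies
\[
\cN\big(P_S,\ V\log^\theta(2d/k)\cdot B_2^k\big)\le2^{O(k)}.
\]
Then one can efficiently find $x\in\{\pm1\}^n$ with
$\|\sum_ix_iv_i\|_X\lesssim V\sqrt r\log^\theta(2d/r)$.
\end{lemma}

\begin{proof}
Start from a vertex $z$ of the polytope $\{z\in[-1,1]^n:\sum_iz_iv_i=0\}$. It
has at most $r$ coordinates in $(-1,1)$. Let $S$ be the current set of such
coordinates, let $k=|S|$, and put $T_k:=V\sqrt k\log^\theta(2d/k)$.

The set $K:=T_kK_S\cap\sqrt kB_2^k$ is a symmetric convex body, and
$K^\circ\subseteq T_k^{-1}P_S+k^{-1/2}B_2^k$. By hypothesis, $K^\circ$ is covered
by $2^{O(k)}$ balls of radius $2k^{-1/2}$. Each of these is covered by $5^k$
balls of half that radius. Theorem~\ref{thm:partial} therefore moves at least
half of the coordinates in $S$ to $\pm1$, and changes $\sum_iz_iv_i$ by a vector
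of norm $O(T_k)$.

Repeat until $S$ is empty. In round $j=0,1,\dots$ we have $k\le r2^{-j}$, so
\eqref{eq:log} gives $T_k\le8\cdot2^{-j/4}T_r$. The total change is $O(T_r)$.
\end{proof}

\subsection{Lifting for Nearly Euclidean Bodies}

\begin{lemma}\label{lem:lift-euclid}
Let $B\subseteq\R^d$ be a symmetric convex body with
$D\subseteq B\subseteq\Delta D$ for an ellipsoid $D$, and let $\cA:\R^d\to\R^n$
be a linear surjection. Then some $n$-dimensional subspace $E$ satisfies
\[
\vol_n(\cA B)^{1/n}\lesssim\log(2\Delta)\cdot\vol_n\big(\cA(B\cap E)\big)^{1/n}.
\]
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm with unit ball $B$. For a $d\times n$ matrix $h$, put
$\ell(h):=(\E\|hg\|^2)^{1/2}$; this is a norm. Choose $u$ maximizing
$\det(\cA u)$ subject to $\ell(u)\le1$, and call the maximum $\delta$. Since
$\cA$ is onto, $\delta>0$. Hence $E:=u(\R^n)$ has dimension $n$. We compare both
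volumes with $\delta$.

\emph{The section is large.} Let $L:=\{a\in\R^n:\|ua\|\le1\}$. Markov's
inequality gives $\gamma_n(2L)\ge3/4$. The Gaussian density is at most $1$, so
$\vol_n(2L)\ge3/4$. Since $\cA(B\cap E)=(\cA u)L$, we obtain
\begin{equation}\label{eq:section}
\vol_n\big(\cA(B\cap E)\big)^{1/n}\gtrsim\delta^{1/n}.
\end{equation}

\emph{The projection is small.} Put $R:=(\cA u)^{-1}\cA$. For every $h$ and
$s>0$, maximality and homogeneity give
\[
\det(I_n+sRh)=\frac{\det(\cA(u+sh))}{\delta}\le\ell(u+sh)^n\le(1+s\ell(h))^n .
\]
Comparing derivatives at $s=0$ yields $\tr(Rh)\le n\,\ell(h)$.

Choose measurably a point $f(g)\in B$ that maximizes $\inn{g}{Ry}$ over
$y\in B$, and take $h:=\E[f(g)g^\top]$. By Theorem~\ref{thm:kconv},
\[
w(RB)=\E\inn{g}{Rf(g)}=\tr(Rh)\le n\,\ell(h)\lesssim n\log(2\Delta).
\]
Urysohn's inequality now gives $\vol_n(RB)^{1/n}\lesssim\log(2\Delta)$. Finally,
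$\vol_n(\cA B)=\delta\cdot\vol_n(RB)$, and the lemma follows from
\eqref{eq:section}.
\end{proof}

\subsection{Lifting for Arbitrary Bodies}

\begin{lemma}\label{lem:surrogate}
Let $B\subseteq\R^d$ be a symmetric convex body and $1\le n\le d$. There are a
symmetric convex body $B'$ and an ellipsoid $D'$ such that
\[
D'\subseteq B'\subseteq2(d/n)^2D',\qquad
\cN(B,2B')\le e^{cn},\qquad \cN(B',2B)\le e^{cn}.
\]
\end{lemma}

\begin{proof}
Take $D$ from Theorem~\ref{thm:regular} and set $t:=d/n$. Define $D':=t^{-1}D$
and $B':=(B\cap tD)+D'$. Then $D'\subseteq B'\subseteq2tD=2t^2D'$.

The body $B$ is covered by $e^{cn}$ translates of $tD$. By \eqref{eq:piece}, it
is covered by as many translates of $2(B\cap tD)\subseteq2B'$. In the other
direction, $D'$ is covered by $\cN(D,tB)\le e^{cn}$ translates of $B$. So
$B'\subseteq B+D'$ is covered by as many translates of $2B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
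Let $B'$ be given by Lemma~\ref{lem:surrogate}, and let $E$ be the subspace that
Lemma~\ref{lem:lift-euclid} gives for $B'$. The first covering bound implies
\[
\vol_n(\cA B)\le(2e^c)^n\,\vol_n(\cA B').
\]
By \eqref{eq:piece} with $C=E$, a translate of $2B$ meets $E$ inside a translate
of $4(B\cap E)$. The second covering bound therefore implies
\[
\vol_n\big(\cA(B'\cap E)\big)\le(4e^c)^n\,\vol_n\big(\cA(B\cap E)\big).
\]
Lemma~\ref{lem:lift-euclid} joins these two inequalities. After taking $n$th
roots, the loss is $O(\log(4d^2/n^2))=O(\log(2d/n))$.
\end{proof}

\section{Spencer's Theorem for Arbitrary Norms}

In this section we prove Theorem~\ref{thm:main}. Fix $v_1,\dots,v_n\in B_X$, and
write $r:=\min(n,d)$ and $V:=\vr_r(X^*)$.

\begin{lemma}\label{lem:volume}
If $|S|=k$ and $1\le k\le r$, then
$\vol_k(P_S)^{1/k}\lesssim V\log(2d/k)/\sqrt k$.
\end{lemma}

\begin{proof}
If $\cA_S$ is not onto, the volume is zero. Otherwise, let $E\subseteq X^*$ be the
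$k$-dimensional subspace that Theorem~\ref{thm:lift} gives for $B_{X^*}$ and
$\cA_S$. Let $J$ be the largest ellipsoid in $B_E=B_{X^*}\cap E$, and write
$\cA_SJ=MB_2^k$ for a $k\times k$ matrix $M$.

Since $\|v_i\|_X\le1$, we have $MB_2^k\subseteq B_\infty^k$. So each row of $M$ has
Euclidean length at most $1$, and $|\det M|\le1$ by Hadamard's inequality.
Linear maps preserve ratios of volumes, and hence
\[
\vol_k(\cA_SB_E)=\vr(E)^k\,\vol_k(\cA_SJ)\le V^k\,\vol_k(B_2^k).
\]
The claim follows from Theorem~\ref{thm:lift}.
\end{proof}

One volume bound does not give a cover, since $P_S$ could be long and thin.
Volume bounds for all coordinate projections do.

\begin{lemma}\label{lem:cover}
Let $|S|=k$ with $1\le k\le r$, and put $s:=V\log(2d/k)/\sqrt k$. Then
$\cN(P_S,2sB_\infty^k)\le2^{O(k)}$.
\end{lemma}

\begin{proof}
Adding the segment $[-se_i,se_i]$ to a compact convex set increases its volume
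by $2s$ times the volume of its projection along $e_i$. The projection of $P_S$
to the coordinates in $I\subseteq S$ is $P_I$. Adding the $k$ coordinate segments
one at a time therefore gives
\[
\vol_k(P_S+sB_\infty^k)=\sum_{I\subseteq S}(2s)^{k-|I|}\,\vol_{|I|}(P_I),
\]
where the term for $I=\emptyset$ is $(2s)^k$. For $|I|=j\ge1$,
Lemma~\ref{lem:volume} and \eqref{eq:log} give, with a universal $C$,
\[
\vol_j(P_I)\le\big(Cs\,(k/j)^{3/4}\big)^j\le(Cs)^j\,(k/j)^j\le(Cs)^je^k .
\]
There are $2^k$ terms, so $\vol_k(P_S+sB_\infty^k)\le2^{O(k)}s^k$.

Take a maximal subset of $P_S$ whose points are at $\ell_\infty$ distance at
least $2s$ from each other. The cubes of radius $s$ around these points have
disjoint interiors and lie in $P_S+sB_\infty^k$, so there are at most $2^{O(k)}$
of them. By maximality, the cubes of radius $2s$ cover $P_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
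Since $2sB_\infty^k\subseteq2V\log(2d/k)\cdot B_2^k$, Lemma~\ref{lem:cover}
verifies the hypothesis of Lemma~\ref{lem:iterate} with $\theta=1$ and with $2V$
in place of $V$.
\end{proof}

\section{Matrix Discrepancy Modulo a Subspace}

We now prove Theorem~\ref{thm:matrix}. Let $X:=\Sym^m/W$ with the quotient of
the operator norm. Its dual is the $d$-dimensional space $Y:=W^\perp$ with the
trace norm. Write $B:=B_Y$, and let $J$ be the largest ellipsoid in $B$. We begin
with a width estimate that does not involve $m$.

\begin{lemma}\label{lem:truncate}
Let $F=\sum_jg_jC_j$, where the $g_j$ are independent standard Gaussians and the
$C_j\in\Sym^m$ satisfy $\sum_j\|C_j\|_\op^2\le\sigma^2$. For every $t\ge1$,
\[
\E\sup_{U\in B\cap tJ}\inn{F}{U}\lesssim\sigma\sqrt{\log(2t)}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the real Hilbert space dual to $Y$ with unit ball $J$. Let
$u:\Sym^m\to H$ send $A$ to the functional $\inn{A}{\cdot}$. Since $J\subseteq B$,
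we have $\|u(A)\|\le\|A\|_\op$. Extend $u$ to complex matrices, with values in
the complexification of $H$, by
\[
Z_1+iZ_2\ \mapsto\ u\big(\tfrac12(Z_1+Z_1^\top)\big)
+i\,u\big(\tfrac12(Z_2+Z_2^\top)\big)\qquad(Z_1,Z_2\text{ real}).
\]
This map is complex linear and has norm at most $\sqrt2$. Apply
Theorem~\ref{thm:gt}, and let $\rho$ be the real part of $(\rho_1+\rho_2)/2$.
Then $\rho\succeq0$, $\tr\rho=1$, and
\begin{equation}\label{eq:state}
\sup_{U\in J}\inn{A}{U}\le2\sqrt{\tr(\rho A^2)}\qquad\text{for all }A\in\Sym^m.
\end{equation}

Set $q:=\lceil\log(2t)\rceil$ and $\lambda:=e\sigma\sqrt{2q}$. By Wick's formula,
$\E F^{2q}$ is a sum over $(2q-1)!!$ pairings. By the triangle inequality, each
pairing contributes a matrix of operator norm at most $\sigma^{2q}$. Thus
$\E\,\tr(\rho F^{2q})\le(2q\sigma^2)^q$.

Write $F=F'+F''$, where $F''$ is the part of the spectral decomposition of $F$
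with eigenvalues outside $[-\lambda,\lambda]$. Then $\|F'\|_\op\le\lambda$ and
$(F'')^2\preceq\lambda^{2-2q}F^{2q}$. Consequently
\[
\E\,\tr\big(\rho(F'')^2\big)\le\lambda^2\Big(\frac{2q\sigma^2}{\lambda^2}\Big)^q
=\lambda^2e^{-2q}\le\frac{\lambda^2}{4t^2}.
\]
For $U\in B\cap tJ$, bound $\inn{F'}{U}$ using $U\in B$, and bound $\inn{F''}{U}$
using \eqref{eq:state}. With Jensen's inequality, the expected supremum is at
most $\lambda+2t\cdot\lambda/(2t)=2\lambda$.
\end{proof}

We apply this lemma twice. The first application cuts $B$ into pieces.

\begin{lemma}\label{lem:john-cover}
For every $t\ge1$, we have $\log\cN\big(B,2(B\cap tJ)\big)\lesssim d/t$.
\end{lemma}

\begin{proof}
Take $|\cdot|$, $\phi_j$ and $c_j$ from Theorem~\ref{thm:john}. By the
Hahn--Banach theorem, $\phi_j=\inn{G_j}{\cdot}$ on $Y$ for some $G_j\in\Sym^m$
with $\|G_j\|_\op\le1$. Put $F:=\sum_jg_j\sqrt{c_j}\,G_j$. For $U\in Y$, the
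variance of $\inn{F}{U}$ is $|U|^2$. So $F$ acts on $(Y,|\cdot|)$ as a standard
Gaussian vector. In this Euclidean structure, Lemma~\ref{lem:truncate} with
$\sigma^2=d$ gives $w(B\cap tJ)\lesssim\sqrt{d\log(2t)}$.

By \eqref{eq:piece}, a translate of $2tJ$ meets $B$ inside a translate of
$2(B\cap2tJ)$. Sudakov's inequality covers the latter set by
$\exp(O(d\log(4t)/t^2))$ translates of $tJ$. Hence
\[
\log\cN(B,tJ)\le\log\cN(B,2tJ)+O\big(d\log(4t)/t^2\big).
\]
The covering number equals $1$ when $t\ge\sqrt d$. Iterating, we get
\[
\log\cN(B,tJ)\lesssim d\sum_{j\ge0}\frac{\log(2^{j+2}t)}{4^jt^2}\lesssim\frac dt .
\]
One more use of \eqref{eq:piece} replaces $tJ$ by $2(B\cap tJ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Let $v_i$ be the class of $A_i$ in $X$. Fix $S\subseteq[n]$ of size $1\le k\le d$
and set $t:=d/k$. By Lemma~\ref{lem:john-cover}, the set $P_S=\cA_SB$ is covered
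by $2^{O(k)}$ translates of $2\cA_S(B\cap tJ)$. Lemma~\ref{lem:truncate} applied
to $F=\sum_{i\in S}g_iA_i$ gives
\[
w\big(\cA_S(B\cap tJ)\big)\lesssim\sqrt{k\log(2d/k)} .
\]
By Sudakov's inequality, each translate is covered by $2^{O(k)}$ Euclidean balls
of radius $\sqrt{\log(2d/k)}$. Lemma~\ref{lem:iterate} with $V=1$ and
$\theta=1/2$ completes the proof.
\end{proof}

\section{Lower Bounds and Examples}

\subsection{The Volume Ratio Is Necessary}

The following lemma is the volumetric lower bound of \cite{LSV86,Ban93}, written
in terms of the dual. We include its proof.

\begin{lemma}\label{lem:lower}
Every $k$-dimensional normed space $Q$ satisfies
$\vb(Q)\ge\dfrac{\sqrt k}{e\sqrt{2\pi}}\,\vr(Q^*)$.
\end{lemma}

\begin{proof}
Choose coordinates in which the largest ellipsoid in $B_{Q^*}$ is $B_2^k$.
Theorem~\ref{thm:john} provides $\phi_j\in B_Q$ with
$\sum_jc_j\phi_j\phi_j^\top=I_k$ and $\sum_jc_j=k$. For an orthogonal projection
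$\Pi$ of rank $s$ we have $\sum_jc_j\|\Pi\phi_j\|_2^2=s$, so some $j$ has
$\|\Pi\phi_j\|_2^2\ge s/k$. Choose $v_1,\dots,v_k$ among the $\phi_j$ in this way,
each time projecting orthogonally to the previous choices. Then
\[
|\det(v_1,\dots,v_k)|\ge\sqrt{k!/k^k}\ge e^{-k/2}.
\]

Let $\Lambda$ be the lattice generated by the $v_i$, and let $\beta:=\vb(Q)$.
Modulo $\Lambda$, each point of $\frac12\Lambda$ has the form
$\frac12\sum_{i\in S}v_i$. This is congruent to $\frac12\sum_{i\in S}x_iv_i$ for
every choice of signs. Thus $\frac12\Lambda\subseteq\Lambda+\frac\beta2B_Q$. By
induction, $2^{-j}\Lambda\subseteq\Lambda+(1-2^{-j})\beta B_Q$ for all $j$. Taking
closures gives $\Lambda+\beta B_Q=\R^k$, and therefore
$\beta^k\vol_k(B_Q)\ge\det\Lambda\ge e^{-k/2}$.

On the other hand, the Blaschke--Santal\'o inequality gives
\[
\vol_k(B_Q)\le\frac{\vol_k(B_2^k)^2}{\vol_k(B_{Q^*})}
=\frac{\vol_k(B_2^k)}{\vr(Q^*)^k}
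\le\Big(\frac{\sqrt{2\pi e/k}}{\vr(Q^*)}\Big)^k .
\]
Combining the two estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Let $Q$ be a $k$-dimensional quotient of $X$. Then $Q^*$ is isometric to a
subspace of $X^*$, so Theorem~\ref{thm:main} and \eqref{eq:log} give
\[
\vb(Q)\lesssim\vr_k(Q^*)\sqrt k\le\sqrt k\,\sup_E\vr(E).
\]
Conversely, a finite-dimensional subspace $E\subseteq X^*$ is the dual of the
quotient of $X$ by $\bigcap_{y\in E}\ker y$. Lemma~\ref{lem:lower} applied to this
quotient gives the reverse inequality.
\end{proof}

\subsection{Passing to Subspaces and Quotients Is Necessary}

Let $X=\ell_1^k\oplus_2\ell_2^{d-k}$, so that
$X^*=\ell_\infty^k\oplus_2\ell_2^{d-k}$. The unit ball of $X^*$ contains $B_2^d$
and lies in the ellipsoid $\{(a,b):\|a\|_2^2/k+\|b\|_2^2\le1\}$. Hence
$\vr(X^*)\le k^{k/(2d)}$.

For $k=\lfloor d/\log d\rfloor$, this gives $\vr(X^*)\le\sqrt e$, while the first
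$k$ coordinate vectors show that $\vb(X)\ge k$. So the volume ratio of the whole
dual does not control $\vb(X)$.

For $k=\lfloor\sqrt d\rfloor$, we have $B_X\subseteq B_2^d$ and
$\E\|g\|_X\le\sqrt{k^2+d}$. Banaszczyk's theorem \cite{Ban98} says that vectors
in $B_2^d$ can be balanced to $O(\E\|g\|_X)$ in any norm, so
$\vb(X)\lesssim\sqrt d$. Yet $\vr(\ell_\infty^k)\gtrsim d^{1/4}$. So Spencer's
bound for $X$ alone does not control the volume ratios in $X^*$.

\subsection{The Logarithmic Factor}

Theorem~\ref{thm:spencer} is tight for $n\le d\le2^n$ (see \cite{Mat09}). The
space $\ell_\infty^d$ is the quotient of $\Sym^d$ by the matrices with zero
diagonal, so Theorem~\ref{thm:matrix} is tight in the same range. The subspaces
of $\ell_1^d$ have bounded volume ratio, so the factor $\log(2d/n)$ in
Theorem~\ref{thm:main} cannot be replaced by anything of smaller order than
$\sqrt{\log(2d/n)}$.

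\end{document}
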